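# Short-range universality in the two-dimensional long-range Ising model above Sak's threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the square-lattice Ising model with a nearest-neighbor coupling plus a weak pair interaction decaying like $\lambda|x|^{-2-\alpha}$. Sak predicted in 1973 that the critical behavior is the short-range one for all $\alpha>7/4$, whereas a competing proposal places the crossover at $\alpha=2$. We prove Sak's prediction for the spin exponent: if $\alpha>7/4$ and $\lambda$ is small, the critical two-point function is bounded above and below by multiples of $|x|^{-1/4}$. The threshold $7/4$ cannot be lowered. The proof combines a renormalization group built on conditional expectations with a free-fermion estimate, which rests on a partition function inequality.

**Contents.** 1. Introduction and main results. 2. The nearest-neighbor model. 3. The long-range model. 4. Proof of the partition function inequalities. Appendix: coarse graining of the weights.

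## 1 Introduction and main results

The critical exponents of a ferromagnet are expected to be independent of its interaction, provided the interaction decays fast enough. How fast is an old question. Write $|x|^{-(d-2+\eta)}$ for the decay of the critical two-point function, and suppose that the couplings decay like $|x|^{-d-\alpha}$. Fisher, Ma and Nickel [FMN] proposed that $\eta=2-\alpha$ up to $\alpha=2$, where $\eta$ would jump to its short-range value $\eta_{\rm SR}$. Sak [S] argued that short-range behavior takes over already at $\alpha=2-\eta_{\rm SR}$. For the planar Ising model this threshold is $7/4$. Sak's scenario is supported by conformal perturbation theory [BRRZ] and by some simulations [LB], and is disputed by others [P, XLFD].

Rigorous results lie on either side of the disputed interval. On the long-range side, $\eta=2-\alpha$ is known for weakly coupled $\varphi^4$ models with $\alpha$ slightly above $d/2$ [LSW]; see [H] for percolation. On the short-range side, fermionic renormalization group methods give universality of the energy correlations [PS, GGM] and of the central charge [GM] for weak perturbations of *finite range*. Conformal universality of the spin correlations for such perturbations was obtained recently in [O]. To our knowledge, the exponent $\eta$ has not been determined for any model with $7/4<\alpha<2$.

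We study the Hamiltonian
$$H=-\sum_e\sigma_e-\lambda\sum_{\{x,y\}}v(x-y)\sigma_x\sigma_y ,\qquad |v(x)|\le |x|^{-2-\alpha}.\tag{1.1}$$
Here $\sigma_x=\pm1$ for $x\in\mathbb Z^2$, the first sum is over nearest-neighbor edges, $\sigma_e$ is the product of the two spins of $e$, and $|x|$ is the sup norm. The function $v$ is real and invariant under rotation by $\pi/2$. Let $\beta_0$ be the critical inverse temperature at $\lambda=0$, and let $\mathbb E$ be the corresponding infinite-volume expectation. Recall that $\mathbb E(\sigma_x\sigma_y)\asymp|x-y|^{-1/4}$ [DHN].

**Theorem 1.1.** *Let $\alpha>7/4$. There are $\lambda_0,C>0$, depending only on $\alpha$, with the following property. For $|\lambda|\le\lambda_0$ there is $\beta_c(\lambda)$, with $|\beta_c(\lambda)-\beta_0|\le C|\lambda|$, such that every Gibbs state $\mu$ of (1.1) at $\beta_c(\lambda)$ satisfies*
$$\limsup_{|x-y|\to\infty}\left|\frac{\mu(\sigma_x\sigma_y)}{\mathbb E(\sigma_x\sigma_y)}-1\right|\le C|\lambda|<1 .\tag{1.2}$$
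*In particular $\eta=1/4$. If $\lambda v\ge0$, then $\beta_c(\lambda)$ is the inverse Curie temperature.*

The condition on $\alpha$ is sharp. Take $v(x)=\|x\|_2^{-2-\alpha}$ and $\lambda>0$. For $\alpha<2$, the infrared bound [FILS] gives $\sum_{|x|\le n}\mu(\sigma_0\sigma_x)\le C_\lambda n^{\alpha}$ in the critical free state. By (1.2), this sum is of order $n^{7/4}$ when $\alpha>7/4$. The short-range law therefore holds above $7/4$ and fails below it. For $7/4<\alpha<2$, the theorem excludes $\eta=2-\alpha$.

We do not treat large $\lambda$ or the marginal case $\alpha=7/4$, and we do not prove that the ratio in (1.2) converges.

Our argument has points in common with that of Giuliani and Mastropietro [GM], whose Grassmann action we use. They fix the temperature so that the effective interaction decays as a power of the scale, which is possible because the exclusion principle removes the marginal quartic term. They then use ferromagnetic positivity to bound the Grassmann partition functions that their expansion does not control. Their expansion cannot be applied to (1.1), since a bond of length $n$ becomes a string of $n$ fermion bilinears whose norm is exponential in $n$. We therefore keep the spins as variables and proceed in two steps:

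1. The critical model remains a free-fermion model when it is conditioned on arbitrary boundary spins. A partition function inequality bounds its propagator uniformly in these spins. The exclusion principle and rotation symmetry then show that the energy is the only even, symmetric observable of dimension less than three.
2. An exact transformation replaces each term of the interaction by its conditional average over a larger box. A long bond gains the factor $L^{-1/8}$ at each end, so it contracts when $\alpha>7/4$. The energy is the only expanding direction, and we cancel it by the choice of $\beta$.

The power counting in item 2 is that of [S, BRRZ]. The transformation is a lattice version of Wegner's redundant perturbations [W]. Our norms are modeled on the polymer norms of [B], and the choice of $\beta$ follows [BS]. We use no result of [O], and we claim no novelty for finite-range interactions.

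Section 2 proves the estimates on the nearest-neighbor model, assuming some inequalities that are established in Section 4. Section 3 constructs the renormalization group and proves Theorem 1.1. A geometric lemma is deferred to the Appendix.

## 2 The nearest-neighbor model

We identify $\mathbb Z^2$ with $\mathbb Z+i\mathbb Z$. The box of radius $r$ about $x$ is $\Lambda_r(x)$; we write $\Lambda_r=\Lambda_r(0)$, and $\partial\Lambda_r$ for its outermost cycle. For a function of the spins, $\|f\|$ is the sup norm and ${\rm osc}f=\max f-\min f$. *Even* and *odd* refer to the global spin flip.

The *interior* of a finite set $Y$ consists of the sites of $Y$ whose four neighbors are in $Y$. We write $\mathbb E_Y$ for the critical conditional expectation given the spins outside this interior. If $f$ is supported in $Y$, so is $\mathbb E_Yf$. Also $\mathbb E_{Y'}\mathbb E_Y=\mathbb E_{Y'}$ for $Y\subset Y'$. Finally, $\varepsilon_x$ is the average of $\sigma_e$ over the four edges at $x$.

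**Proposition 2.1.** *There is a linear functional $\mathfrak a$ on even local functions, invariant under translations and under every $\mathbb E_Y$, with $\mathfrak a(1)=0$ and $\mathfrak a(\sigma_e)=1$, such that the following holds. Let $\kappa>0$ and $1\le r\le R$, and let $f$ be even and supported in $\Lambda_r$. Then*
$$|\mathfrak a(f)|\le C_\kappa r^{1+\kappa}\|f\|,\qquad \|\mathbb E_{\Lambda_R}f-\mathbb Ef\|\le C_\kappa R^\kappa\,\frac rR\,\|f\|.\tag{2.1}$$
*If $f$ is also invariant under rotation by $\pi/2$, then*
$$\big\|(\mathbb E_{\Lambda_R}-\mathbb E)\big(f-\mathfrak a(f)\varepsilon_0\big)\big\|\le C_\kappa R^\kappa\Big(\frac rR\Big)^3\|f\|.\tag{2.2}$$

### 2.1 Partition function inequalities

We condition on the values of the $\sigma_e$ on one of two sets of edges. An *inner* condition fixes them on all edges of $\Lambda_r$. An *outer* condition fixes them along $\partial\Lambda_R$. Only conditions of positive probability are considered.

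For a simple dual path $\Gamma$, let $\mathcal D_\Gamma=\prod_e e^{-2\beta_0\sigma_e}$, the product being over the edges crossed by $\Gamma$. Its expectation is the ratio of the partition functions with and without a reversal of the couplings along $\Gamma$.

**Lemma 2.2.**

*(a) Let $\omega$ be an inner condition and let the edges crossed by $\Gamma$ lie outside $\Lambda_{2r}$; or let $\omega$ be an outer condition and let these edges lie in $\Lambda_{R/2}$. Then $\mathbb E(\mathcal D_\Gamma\,|\,\omega)\le C$.*

*(b) If $f$ is odd and supported in $\Lambda_r$, and $1\le r\le R$, then $\|\mathbb E_{\Lambda_R}f\|\le C(r/R)^{1/8}\|f\|$.*

*(c) If $e$ is an edge at the origin, then $\|\mathbb E_{\Lambda_R}\sigma_e-\mathbb E\sigma_e\|\le C/R$.*

The proof is in Section 4. We also use the theorem of Hongler and Smirnov [HS]: with plus boundary conditions and $e$ at the origin,
$$\mathbb E^+_{\Lambda_R}\sigma_e-\mathbb E\sigma_e\sim c/R,\qquad c>0.\tag{2.3}$$

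### 2.2 Grassmann representation

Attach a Grassmann variable $\phi_{x,j}$ to the half-edge leaving $x$ in the direction $i^j$, with the convention $\phi_{x,j+4}=-\phi_{x,j}$. For $e=\{x,x+i^j\}$ put $B_e=\phi_{x,j}\phi_{x+i^j,j+2}$, which does not depend on the orientation of $e$. Let
$$\mathcal S=\sum_x\sum_{0\le j<k\le3}\phi_{x,j}\phi_{x,k}+\sum_et_eB_e=\tfrac12(\phi,A\phi).$$
This is the action of [GM, Section 2], with $(\phi_0,\phi_1,\phi_2,\phi_3)=(\overline H,-\overline V,H,-V)$. For constant $t_e$ it is invariant under the rotation $(x,j)\mapsto(ix,j+1)$.

We use two classical identities, valid in a finite box $\Lambda$ with free boundary and arbitrary real $t_e$ (see [KC, CCK]).

- The integral of $e^{\mathcal S}$ equals $\pm2^{-|\Lambda|}\sum_\sigma\prod_e(1+t_e\sigma_e)$.
- The integral of $\phi_{x,j}\phi_{y,k}e^{\mathcal S}$, for two distinct half-edges, is up to a sign the same sum with three changes. The factor $\sigma_x\sigma_y$ is inserted, the edges carrying the two half-edges are deleted, and $t_e$ changes sign on the edges crossed by a dual path $\Gamma$ joining the deleted edges.

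Set $t_e=t=\tanh\beta_0=\sqrt2-1$. By the first identity, a multilinear polynomial in the $\sigma_e$ has the same expectation as the Grassmann polynomial obtained by the substitution $\sigma_e\to t+(1-t^2)B_e$.

By the second identity, the propagator $G=\langle\phi\phi\rangle$ has an infinite-volume limit, bounded by $C\,\mathbb E\mathcal D_\Gamma$. By duality this bound is a critical two-point function, so $G$ vanishes at large distances. Moreover $AG=GA=-1$.

The symbol of $A$ has determinant proportional to $2-\cos k_1-\cos k_2$. Applying the adjugate of $A$ shows that the components of any solution of $AF=0$ are discrete harmonic. By Liouville's theorem, $G$ is therefore the Fourier inverse of $-A$. The symbol has rank two at $k=0$, as the next computation shows, so its adjugate vanishes there. Hence $G$ is a combination of differences of the potential kernel, and
$$|G(x,j;y,k)|\le C/(1+|x-y|).\tag{2.4}$$

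*Slowly varying solutions.* We have $(AF)_{x,j}=F_{x,j+1}+F_{x,j+2}+F_{x,j+3}+tF_{x+i^j,j+2}$. Write $F_{x,j}=\sum_pe^{i\pi pj/2}F_p(x)$, with $p\in\{\pm\frac12,\pm\frac32\}$ taken modulo $4$. Then $AF=0$ reads
$$\big(1+t+2\cos\tfrac{\pi p}2\big)F_p=t\big(\partial F_{p-1}+\bar\partial F_{p+1}\big)+O(\nabla^2F),$$
where $\partial,\bar\partial$ are the symmetric discrete Cauchy–Riemann operators. The coefficient on the left is $2\sqrt2$ for the *massive* modes $p=\pm\frac12$, and zero for the *massless* modes $p=\pm\frac32$.

Suppose that $AF=0$ and $|F|\le1$ on a box of radius $n$. By harmonicity, the $k$-th differences of $F$ are $O(n^{-k})$ on the concentric box of radius $n/2$. On that box,
$$F_{\pm1/2}=O(n^{-1}),\qquad \bar\partial F_{-3/2}=O(n^{-2}),\qquad \partial F_{3/2}=O(n^{-2}),\tag{2.5}$$
and each further difference gains a factor $n^{-1}$.

### 2.3 The conditioned propagator

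Imposing a condition $\omega$ amounts to changing $t_e$ into $\omega_e$ on the conditioned edges. Its indicator is thus represented by a multiple of $e^{(\phi,U_\omega\phi)/2}$, where $U_\omega$ is supported on their half-edges. We have $\langle e^{(\phi,U_\omega\phi)/2}\rangle^2=\det(1-GU_\omega)\neq0$. The conditioned model is again Gaussian, with propagator
$$G^\omega=G+c_\omega,\qquad c_\omega=GN_\omega G,\qquad N_\omega=U_\omega(1-GU_\omega)^{-1}.$$
The kernel $c_\omega$ is real and antisymmetric. It solves $AF=0$ in each variable away from the conditioned edges.

For distinct unconditioned edges $e=\{x,x+i^j\}$ and $e'$, Wick's rule gives
$$\mathbb E(\sigma_e|\omega)-\mathbb E\sigma_e=(1-t^2)\,c_\omega(x,j;x+i^j,j+2),\qquad {\rm Cov}(\sigma_e,\sigma_{e'}|\omega)=-(1-t^2)^2\det G^\omega|_{e\times e'},\tag{2.6}$$
where $G^\omega|_{e\times e'}$ is the $2\times2$ block indexed by the half-edges of $e$ and $e'$.

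**Lemma 2.3.** *Let $0<\kappa<1$. For an outer condition, $|c_\omega|\le C_\kappa/R'$ when both sites are in $\Lambda_{R'}$, where $R'=R^{1-\kappa}/4$. For an inner condition, $|c_\omega|\le C_\kappa/\rho$ when both sites are outside $\Lambda_\rho$, provided $\rho\ge4r^{1+\kappa}$.*

*Proof.* Let $S(\rho)$ be the supremum of $|c_\omega|$ over pairs of sites in $\Lambda_\rho$ in the outer case, and over pairs outside $\Lambda_\rho$ in the inner case. The second Grassmann identity and Lemma 2.2(a) give $S(\rho)\le C$ for $\rho\le R/4$, respectively $\rho\ge4r$.

Put $\rho'=2\rho$ in the outer case and $\rho'=\rho/2$ in the inner case. We claim that for every $M$ there is $C_M$ such that, whenever $\rho'$ is in the above range,
$$S(\rho)\le C_M/\rho+S(\rho')/M .\tag{2.7}$$

Suppose not. Then there is a sequence of conditions and radii with $\rho S(\rho)\to\infty$ and $S(\rho')\le MS(\rho)$. Since $S\le C$, we have $\rho\to\infty$. By harmonicity, a subsequence of the kernels $c_\omega(\rho z,j;\rho w,k)/S(\rho)$ converges locally uniformly on $\Omega\times\Omega$. Here $\Omega=\{|z|<2\}$ in the outer case and $\Omega=\{|z|>\frac12\}$ in the inner case.

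The limit is not zero, because $S(\rho)$ is attained at sites within distance one of $\Lambda_\rho$. In the inner case this follows from the maximum principle, as $c_\omega$ vanishes at infinity. By (2.5), the limit has the form
$${\rm Re}\big[\zeta^{j+k}c_1(z,w)+\zeta^{j-k}c_2(z,w)\big],\qquad \zeta=e^{-3\pi i/4}.$$
Both $c_1$ and $c_2$ are holomorphic in $z$. In the variable $w$, $c_1$ is holomorphic and $c_2$ is antiholomorphic. Antisymmetry gives $c_1(z,z)=0$ and ${\rm Re}\,c_2(z,z)=0$.

Take horizontal edges $e,e'$ near $\rho z$ and $\rho w$, with $z\ne w$. Surround them by disjoint unconditioned boxes of radius proportional to $\rho$. Lemma 2.2(c) and the Markov property show that the two quantities in (2.6) are $O(\rho^{-1})$ and $O(\rho^{-2})$.

Divide the first by $S(\rho)$ and pass to the limit. This gives ${\rm Im}\,c_2(z,z)=0$. Thus $c_2$ vanishes on the diagonal, and hence identically, since $\Omega$ is connected. Divide the second by $S(\rho)^2$ and use (2.4). The limiting determinant is $-|c_1(z,w)|^2$, so $c_1=0$ as well. This contradiction proves (2.7).

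Now choose $M=2^{2/\kappa}$ and iterate (2.7) until the radius is comparable to $R$, respectively to $r$. The first terms sum to $O(1/\rho)$. The last term is at most $C(\rho/R)^{2/\kappa}$, respectively $C(r/\rho)^{2/\kappa}$. For the stated radii it is also $O(1/\rho)$. ∎

### 2.4 Proof of Proposition 2.1

Fix a small $\kappa$ and put
$$\rho=16\,rR^\kappa,\qquad R'=R^{1-\kappa}/4,\qquad\delta=\rho/R'.$$
Assume for now that $\delta$ is smaller than a suitable constant. Let $\eta$ be an inner condition and $\xi$ an outer one. Constants may depend on $\kappa$.

*Taylor expansion of $c_\xi$.* The kernel
$$K(x,j;y,k)=-(1-t^2)^{-1}\sin\big(3\pi(k-j)/4\big)$$
is antisymmetric, has rank two, and satisfies $AK=0$. The massless part of $c_\xi$ at $x=y=0$ is an antisymmetric $2\times2$ matrix. It therefore equals $\tau K$ for some $\tau=\tau(\xi)=O(1/R')$. Lemma 2.3 and (2.5) give
$$c_\xi=\tau K+O(\rho/R'^2)\quad\text{on }\Lambda_{3\rho}\times\Lambda_{3\rho}.\tag{2.8}$$

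Let $\bar c$ be the average of $c_\xi$ over the four rotations of $\xi$. It has the same $\tau$, and its modes satisfy $e^{i\pi(p+q)/2}\bar c_{pq}(ix,iy)=\bar c_{pq}(x,y)$. This has the following consequences.

- For $p=-q=\pm\frac32$, the gradient at the origin vanishes.
- For $p=q=-\frac32$, only the $\bar\partial$ derivatives can be nonzero at the origin. They are $O(R'^{-3})$ by (2.5). The case $p=q=\frac32$ is the complex conjugate.
- If exactly one index is massive, then $\bar c_{pq}(0,0)=0$ and the gradient is $O(R'^{-3})$.
- If both indices are massive, then $\bar c_{pq}=O(R'^{-3})$.

Hence
$$\bar c=\tau K+O(\rho^2/R'^3)\quad\text{on }\Lambda_{3\rho}\times\Lambda_{3\rho}.\tag{2.9}$$

*The functional $\mathfrak a$.* Write an even local $f$ as a multilinear polynomial in the $\sigma_e$, and make the substitution of Section 2.2. Let $\mathfrak a(f)$ be the derivative at $\tau=0$ of its Gaussian expectation with covariance $G+\tau K$. Then $\mathfrak a(\sigma_e)=1$, and $\mathfrak a$ is translation invariant.

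For fixed $f$ and plus boundary conditions, (2.8) gives $\mathbb E^+_{\Lambda_R}f-\mathbb Ef=\tau\mathfrak a(f)+O(R^{3\kappa-2})$. By (2.3), $\tau\sim c/R$. Therefore
$$\mathfrak a(f)=c^{-1}\lim_{R\to\infty}R\,(\mathbb E^+_{\Lambda_R}f-\mathbb Ef).$$
In particular, $\mathfrak a(f)$ does not depend on the polynomial representing $f$, and $\mathfrak a(\mathbb E_Yf)=\mathfrak a(f)$. Representing $f$ through the indicators of the inner conditions gives
$$\mathfrak a(f)=-\tfrac12\mathbb E[f\,{\rm Tr}(N_\eta K)].$$

*A relative determinant.* The ratio $\mathcal Z=\mathbb P(\eta|\xi)/\mathbb P(\eta)$ satisfies
$$\mathcal Z^2=\frac{\det(1-G^\xi U_\eta)}{\det(1-GU_\eta)}=\det(1-c_\xi N_\eta).$$
Let $\chi$ equal $1$ on $\Lambda_\rho$ and $0$ outside $\Lambda_{2\rho}$, with gradient $O(1/\rho)$. Put $T=[A,\chi]$. If $AF=0$ on $\Lambda_{3\rho}$, then $\chi F=-GTF$. Applying this in both variables of $c_\xi$, and of $K$, we obtain
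$$\mathcal Z^2=\det(1+\tilde c\,c_\xi),\qquad \mathfrak a(f)=\tfrac12\mathbb E[f\,{\rm Tr}(\tilde cK)],\qquad\tilde c=T^{\sf T}c_\eta T .$$

The antisymmetric matrix $\tilde c$ is supported on $O(\rho^2)$ sites of $\Lambda_{3\rho}\setminus\Lambda_{\rho/2}$. Its entries are $O(\rho^{-3})$ by Lemma 2.3. For any kernel $F$ on these sites, the Hilbert–Schmidt inequality bounds the trace norm:
$$\|\tilde cF\|_1\le C\rho\sup|F|.\tag{2.10}$$
The formula for $\mathfrak a(f)$ does not involve $\xi$. Using it with $\rho=16r^{1+\kappa}$ proves the first bound in (2.1).

With $X=\tilde c\,c_\xi$ we have $\|X\|_1\le C\delta$, and hence
$$\mathcal Z=1+\tfrac12{\rm Tr}X+\tfrac18({\rm Tr}X)^2-\tfrac14{\rm Tr}X^2+O(\delta^3).$$
Since $\mathbb E(f|\xi)=\mathbb E(f\mathcal Z)$, this proves the second bound in (2.1), after renaming $\kappa$.

Now comes the cancellation due to the exclusion principle. Since $K$ has rank two and both $K$ and $\tilde c$ are antisymmetric, the two nontrivial eigenvalues of $\tilde cK$ coincide. The quadratic terms above therefore cancel for $X=\tau\tilde cK$. By (2.8) and (2.10), they are $O(\delta^3)$ for the true $X$. Thus
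$$\mathcal Z=1+\tfrac12{\rm Tr}(\tilde c\,c_\xi)+O(\delta^3).$$

If $f$ is rotation invariant, we may average over the rotations of $\xi$. Then (2.9) gives
$$\mathbb E(f|\xi)-\mathbb Ef=\tau(\xi)\,\mathfrak a(f)+O(\delta^3\|f\|).$$
Subtract $\mathfrak a(f)$ times the same formula for $\varepsilon_0$, in which $r=1$. This yields (2.2), again after renaming $\kappa$.

Finally, if $\delta$ is not small, then $r/R\ge cR^{-2\kappa}$. In that case both estimates follow from Lemma 2.2(c) and the bound on $\mathfrak a(f)$. ∎

## 3 The long-range model

Fix $s$ with $7/4<s<\min(\alpha,2)$, and put
$$\theta=\tfrac12\big(s-\tfrac74\big),\qquad\gamma=\theta/12 .$$
Let $L_*$ be a large constant. Define $\ell_0=1$ and $\ell_{j+1}=L_j\ell_j$, where $L_j$ is the least power of $3$ not smaller than $\max(L_*,\ell_j^\gamma)$.

The ratios $L_j$ grow in order to absorb the factors $R^\kappa$ in Proposition 2.1. Since $\ell_{j+1}\le L_j^{1+1/\gamma}$, we can fix $\kappa$ so small that $\ell_{j+1}^{3\kappa}\le L_j^{\theta/2}$ for all $j$. Until $L_*$ is chosen in Section 3.3, constants are independent of $j$ and $L_*$.

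### 3.1 Effective potentials

A *$j$-block* is a square of side $\ell_j$ centered at a point of $\ell_j\mathbb Z^2$. Distances between $j$-blocks are measured in units of $\ell_j$. For a finite nonempty set $X$ of $j$-blocks, put $D(X)=1+{\rm diam}X$ and
$$w(X)=\min_T\prod_{e\in T}2^{1/8}|e|^s ,$$
where $T$ ranges over all trees with vertex set $X$. If $X$ and $Y$ intersect, then $w(X\cup Y)\le w(X)w(Y)$.

A *potential* on scale $j$ is a family $U=(U_X)$, with $U_X$ a function of the spins in $X$. Its norms are
$$\|U\|_a=\sup_b\sum_{X\ni b}w(X)e^{a|X|}\|U_X\|,\qquad\|U\|=\|U\|_0 .$$
From now on $a=1/40$. A *Gibbs state for $U$* is a DLR state with formal weight $\exp(\beta_0\sum_e\sigma_e+\sum_XU_X)$.

We call $U$ *symmetric* if its terms are real and even, and if it is invariant under block translations and rotation by $\pi/2$. A *source at $x$* is a potential all of whose terms contain the block of $x$. We identify a source with the sum of its terms.

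Group the blocks into centered squares of $L\times L$ blocks, and let $\bar X$ be the set of these larger blocks that meet $X$. The following lemma is proved in the Appendix.

**Lemma 3.1.** *For each $X$ there is $q\ge1$ such that $X$ is a union of at most two sets of diameter less than $q$, and such that for all odd $L\ge17$,*
$$w(\bar X)e^{a|X|}\le\frac{C\,w(X)}{m^s\min(q,L)},\qquad m=\min(D(X),L).\tag{3.1}$$

Letting $L\to\infty$ gives $w(X)\ge cD(X)^s$. The next lemma is where the threshold $7/4$ originates.

**Lemma 3.2.** *Let $f$ be even and supported in a set $X$ of blocks of side $\ell$. If the interior of $Y$ contains all blocks within distance $m/4$ of $X$, then*
$$w(\bar X)e^{a|X|}\,{\rm osc}\,\mathbb E_Yf\le C(\ell m)^\kappa m^{-s-1/4}\,w(X)\|f\|.\tag{3.2}$$

*Proof.* By (3.1) it suffices to prove
$${\rm osc}\,\mathbb E_Yf\le C(\ell m)^\kappa\big(\min(q,L)/m\big)^{1/4}\|f\|.$$
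This is trivial if $q>m/100$.

Otherwise $X$ lies in two boxes of radius $q\ell$ whose centers are at distance at least $m\ell/2$. The concentric boxes of radius $m\ell/10$ are disjoint and contained in $Y$, so we may first average over each of them. Since $f$ is even, it is the sum of a part that is odd in both boxes and a part that is even in both.

By Lemma 2.2(b), applied twice, the average of the first part is $O((q/m)^{1/4}\|f\|)$. By (2.1), applied twice, the average of the second is a constant plus $O((\ell m)^\kappa(q/m)\|f\|)$. ∎

### 3.2 An exact averaging transformation

In this subsection the scale is fixed. We consider pairs of potentials $(P,Q)$ with $P_Y=0$ whenever $|Y|>72$. The aim is to replace $P$ by $\bar P=(\mathbb E_YP_Y)_Y$, at the cost of a second-order error.

**Lemma 3.3.** *There is an analytic map $\Phi(P,Q)$, defined when $\|P\|_a+\|Q\|_a$ is small enough, with the following properties.*

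*(a) $\|\Phi-\bar P-Q\|\le C(\|P\|_a+\|Q\|_a)^2$.*

*(b) The term $\Phi_Z$ depends only on the $P_Y,Q_Y$ with $Y\subset Z$. The map $\Phi$ preserves reality and commutes with block translations, rotations and the spin flip.*

*(c) Let $P,Q$ be real and let $\mu$ be a Gibbs state for $P+Q$. For $i=1,2$, let $F^i=P^i+Q^i$ be real sources of finite $a$-norm, with $P^i$ a single term on at most $72$ blocks. Write $\partial_i$ for the derivative in the direction $(P^i,Q^i)$. Then there is a Gibbs state $\mu'$ for $\Phi(P,Q)$ such that*
$$\mu(F^1F^2)=\mu'\big(\partial_1\Phi\cdot\partial_2\Phi+\partial_1\partial_2\Phi\big).\tag{3.3}$$

*Proof.* For a potential $U$, let $\mathbb E^U_Y$ be $\mathbb E_Y$ tilted by $\exp\sum_{Z\cap Y\ne\emptyset}U_Z$. Expand it in conditional cumulants:
$$\mathbb E_Y^UP_Y=\sum_{n\ge0}\frac1{n!}\sum_{Z_1,\dots,Z_n\text{ meeting }Y}\mathbb E_Y(P_Y;U_{Z_1};\dots;U_{Z_n}).\tag{3.4}$$
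A tilt whose exponent has norm at most $1/2$ gives an expectation bounded by $5\|P_Y\|$. By Cauchy's estimate, the cumulant in (3.4) is therefore at most $5(2e)^nn!\,\|P_Y\|\prod_i\|U_{Z_i}\|$.

Assign each term of (3.4) to the set $Y\cup Z_1\cup\dots\cup Z_n$ and sum over $Y$. Call the resulting potential $\Psi(U)$. For $0\le u\le1$ we solve
$$U(u)=(1-u)P+Q+\int_0^uW(u')\,du',\qquad W(u)=\Psi(U(u)),\tag{3.5}$$
and we set $\Phi=U(1)$.

*Existence.* We use the norm
$$[W]=\sup_b\sum_{Z\ni b}w(Z)\int_0^1e^{a(1-u)|Z|}\|W_Z(u)\|\,du .$$
Let $p=\|P\|_a+\|Q\|_a+[W]$. The first equation in (3.5) implies
$$\sup_u\|U(u)\|_{a(1-u)}\le p,\qquad \sup_b\sum_{Z\ni b}|Z|\,w(Z)\int_0^1e^{a(1-u)|Z|}\|U_Z(u)\|\,du\le\frac pa .\tag{3.6}$$
The second bound follows from $\int_{u'}^1|Z|e^{a(1-u)|Z|}du\le a^{-1}e^{a(1-u')|Z|}$.

Consider the terms of order $n\ge1$ in (3.4) that contain a given block $b$, and use the submultiplicativity of $w$. If $b\in Y$, each sum over $Z_i$ costs at most $72p$, by the first bound in (3.6). If $b\in Z_i$, the sum over $Y$ costs $|Z_i|\,\|P\|_a$. We then use the second bound for $Z_i$ and the first bound for the other sets. For small $p$, summing over $n$ gives
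$$[\Psi(U)-\bar P]\le C\|P\|_a\,p .$$
The map $W\mapsto\Psi(U)$ is thus analytic, and by Cauchy's estimate it is a contraction on a small ball. This proves (a). Property (b) holds for every Picard iterate, and hence for $\Phi$.

*Change of measure.* Suppose first that $P$ has finitely many terms. Then $\Delta(u)=\sum_Z(U_Z(u)-U_Z(0))$ converges absolutely, and the normalization of $e^{\Delta(u)}\mu$ is a Gibbs state for $U(u)$. Its DLR equations give
$$\frac d{du}\mu(e^{\Delta(u)})=\sum_Y\mu\Big(e^{\Delta(u)}\big(\mathbb E^{U(u)}_YP_Y-P_Y\big)\Big)=0 .$$
So $\mu'=e^{\Delta(1)}\mu$ is a Gibbs state for $\Phi$.

Apply the same identity after adding $h_1F^1+h_2F^2$ to the potential, with $h_1,h_2$ real and small. We get
$$\mu(e^{h_1F^1+h_2F^2})=\mu'(e^{\Phi(h)-\Phi(0)}).$$
By (b), each term of $\Phi(h)-\Phi(0)$ contains one of the two source blocks, so the exponent converges absolutely. Differentiation at $h=0$ gives (3.3).

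For general $P$, move to $Q$ all terms of $P$ that are not contained in a large box. By (b), this changes neither $\Phi_Z$ nor its derivatives for $Z$ inside the box. The other terms containing a given block have uniformly small total norm, because $w(Z)\ge cD(Z)^s$. As the box grows, any weak limit point of the states $\mu'$ is therefore a Gibbs state for $\Phi$ and satisfies (3.3). ∎

### 3.3 Renormalization group analysis

Let $V_0$ be the potential on scale $0$ with terms $(\beta-\beta_0)\sigma_e$ and $\beta\lambda v(x-y)\sigma_x\sigma_y$. It is symmetric, and its Gibbs states are those of (1.1). Since $s<\alpha$, for $\beta$ near $\beta_0$ we have
$$\|V_0\|\le C(|\beta-\beta_0|+|\lambda|).$$

*One step.* Let $V=V_j$ be symmetric, and write $\ell=\ell_j$, $L=L_j$. For a set $\bar X$ of $(j+1)$-blocks, let $\bar X^+$ consist of the blocks within distance one of $\bar X$. We distribute the terms of $V$ between two potentials $P,Q$ on scale $j+1$.

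1. If $D(X)\le L/20$, we call $X$ *small*. For each $b\in X$, put $V_X/|X|$ into the term of $P$ indexed by $\bar b^+$.
2. If $X$ is not small and $|\bar X|\le8$, put $V_X$ into the term of $P$ indexed by $\bar X^+$.
3. Otherwise put $V_X$ into the term of $Q$ indexed by $\bar X$.

By (3.1),
$$\|P\|_a+\|Q\|_a\le CL^2\|V\|.\tag{3.7}$$
If this is small, define $V_{j+1}$ to be $\Phi(P,Q)$ with the $\mathbb E$-mean subtracted from each term. It is symmetric and has the same Gibbs states as $\Phi(P,Q)$.

The only *running coupling constant* is
$$\nu_j=\frac1{\ell_j}\sum_{X\ni0}\frac{\mathfrak a\big((V_j)_X\big)}{|X|}.$$
By (2.1) and $w\ge cD^s$, this linear functional of $V_j$ has norm at most $C\ell_j^\kappa$.

**Lemma 3.4.** *If $L_j^2\|V_j\|$ is small enough, then*
$$\|V_{j+1}\|\le C\big(L_j^{-3\theta/2}\|V_j\|+L_j|\nu_j|+L_j^4\|V_j\|^2\big),\qquad|\nu_{j+1}-L_j\nu_j|\le CL_j^5\|V_j\|^2 .\tag{3.8}$$

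*Proof.* The quadratic terms come from Lemma 3.3(a) and (3.7). It remains to study $\bar P+Q$, modulo constants.

Regrouping and averaging preserve the amount of $\mathfrak a$ per unit area. The linear part of $\nu_{j+1}$ is therefore $L^2\ell\nu_j/(L\ell)=L\nu_j$. This proves the second estimate.

For the first estimate we consider the three classes of terms. In each class, passing to the larger blocks costs an entropy factor $CL^2$.

*Third class.* Here $|\bar X|>8$, which forces $q>L$ and $D(X)>L$. By (3.1), these terms contribute at most $CL^{1-s}\|V\|$.

*Second class.* Here $m\ge L/20$. By (3.2), these terms contribute at most $C(\ell L)^\kappa L^{7/4-s}\|V\|$.

*Small terms.* Fix a block $b$ with center $x$. For $d$ a power of $2$, let $f_d$ be the sum of $V_X/|X|$ over the small sets $X\ni b$ with $d/2<D(X)\le d$. This function is even and invariant under rotation about $x$. So is
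$$g_d=\mathbb E_{\Lambda_{2d\ell}(x)}f_d-\mathbb Ef_d .$$
By (3.2), $\|g_d\|\le C(\ell L)^\kappa d^{-s-1/4}\|V\|$. Also $\mathfrak a(g_d)=\mathfrak a(f_d)$.

The region $Y=\bar b^+$ contains $\Lambda_{L\ell}(x)$. Applying (2.2) to $g_d$ gives
$$\mathbb E_Yf_d={\rm const}+\mathfrak a(f_d)\,(\mathbb E_Y\varepsilon_x-\mathbb E\varepsilon_x)+O\big((\ell L)^{2\kappa}(d/L)^3d^{-s-1/4}\|V\|\big).$$
Since $s+\frac14<3$, the errors sum over $d$ to $O((\ell L)^{2\kappa}L^{-s-1/4}\|V\|)$.

The sum $\sum_d\mathfrak a(f_d)$ differs from $\ell\nu_j$ only by the contribution of the sets that are not small. For such a set, with $D=D(X)$, first average $V_X$ over $\Lambda_{2D\ell}(x)$. Then apply (3.2) with an arbitrarily large block ratio, followed by (2.1). This gives
$$|\mathfrak a(V_X)|\le C(\ell D)^{1+2\kappa}D^{-s-1/4}w(X)\|V_X\|.$$
As $D>L/20$, it follows that
$$\Big|\sum_d\mathfrak a(f_d)\Big|\le\ell|\nu_j|+C\ell(\ell L)^{2\kappa}L^{3/4-s}\|V\|.$$

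By Lemma 2.2(c), $\|\mathbb E_Y\varepsilon_x-\mathbb E\varepsilon_x\|\le C/(L\ell)$. Including the entropy factor, the small terms contribute at most
$$CL|\nu_j|+C(\ell L)^{2\kappa}L^{7/4-s}\|V\|.$$
Finally, $7/4-s=-2\theta$ and $(\ell L)^{2\kappa}\le L^{\theta/2}$. This proves (3.8). ∎

*The choice of the temperature.* Let $\lambda\neq0$, and put $\delta_j=C_1|\lambda|\ell_j^{-\theta}$. We choose $C_1$ and $L_*$ large, and then $\lambda_0$ small. Since $7\gamma<\theta$, we may assume that $L_j^7\delta_j\le1$ for all $j$. We claim that there is a $\beta$ for which
$$\|V_j\|\le\delta_j,\qquad|\nu_j|\le L_j^{-2}\delta_j\qquad\text{for all }j\ge0.\tag{3.9}$$

We construct nested closed intervals $I_j$ with two properties: (3.9) holds on $I_j$ up to scale $j$, and $\nu_j$ takes the two values $\pm L_j^{-2}\delta_j$ at the endpoints of $I_j$.

We have $\nu_0=2(\beta-\beta_0)+\beta\lambda c_v$, where $c_v$ is a bounded constant. The second inequality in (3.9) at $j=0$ therefore defines an interval $I_0$. On it, $|\beta-\beta_0|\le C(L_0^{-2}\delta_0+|\lambda|)$, so that $\|V_0\|\le\delta_0$.

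Given $I_j$, the first estimate in (3.8) shows that on $I_j$
$$\|V_{j+1}\|\le C\big(L_j^{-3\theta/2}+L_j^{-1}+L_j^{-3}\big)\delta_j\le L_j^{-\theta}\delta_j=\delta_{j+1}.$$
By the second estimate, $\nu_{j+1}$ has opposite signs at the two endpoints of $I_j$. Its absolute value there is at least $\delta_j/(2L_j)$, which exceeds $L_{j+1}^{-2}\delta_{j+1}$. By continuity in $\beta$, there is a subinterval $I_{j+1}$ with the required properties.

We take $\beta_c(\lambda)$ in $\bigcap_jI_j$. From now on $\beta=\beta_c(\lambda)$, and constants may depend on $L_*$ and $C_1$.

### 3.4 Computation of the spin correlation

*The flow of a single spin.* Let $F_0^x$ be the source with the single term $\sigma_x$. Given $F_j^x$, let $Y_{j+1}$ be the $3\times3$ square of $(j+1)$-blocks centered at the block of $x$. Put the small terms of $F_j^x$ into a single term $P^x$ on $Y_{j+1}$. Put each other term, supported on $X$, into the term of $Q^x$ indexed by $\bar X$. By (3.1),
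$$\|P^x\|_a+\|Q^x\|_a\le C\|F_j^x\|.$$

Define $F^x_{j+1}$ as the derivative of $\Phi$ in the direction $(P^x,Q^x)$, taken at the pair $(P,Q)$ built from $V_j$. By Lemma 3.3(b), it is a source at $x$ with odd terms. By Lemma 3.3(a) and Cauchy's estimate,
$$F_{j+1}^x=\mathcal M_jF_j^x+\mathcal R_j,\qquad \mathcal M_jF^x_j=\bar P^x+Q^x,\qquad\|\mathcal R_j\|\le CL_j^2\delta_j\|F_j^x\|.\tag{3.10}$$

For every odd source $F$ at $x$ on scale $i$, and every $k\geq i$, we claim that
$$\|\mathcal M_{k-1}\cdots\mathcal M_iF\|\le C(\ell_i/\ell_k)^{1/8}\|F\|,\tag{3.11}$$
with $C$ independent of $i$ and $k$. To see this, follow one term $F_X$.

- If it is never averaged, then $D(X)\ge c\ell_k/\ell_i$. Then (3.1), with ratio $\ell_k/\ell_i$, gives the gain $(\ell_i/\ell_k)^s$.
- If it is averaged once, it is small at every later step, and it ends as $\mathbb E_{Y_k}F_X$. Lemma 2.2(b) bounds this by $C(D(X)\ell_i/\ell_k)^{1/8}\|F_X\|$.

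This proves (3.11). Combining it with (3.10), the numbers $z_k=\ell_k^{1/8}\|F_k^x\|$ satisfy
$$z_k\le C+C\sum_{j<k}L_j^3\delta_jz_j .$$
Since $\sum_jL_j^3\delta_j\le C|\lambda|$, they are bounded. For $k\ge1$ we conclude that
$$\|F_k^x\|\le C\ell_k^{-1/8},\qquad\|F_k^x-\mathbb E_{Y_k}\sigma_x\|\le C|\lambda|\,\ell_k^{-1/8}.\tag{3.12}$$

*Two spins.* Let $\mu$ be a Gibbs state of (1.1), and let $n=|x-y|$ be large. Define $J$ by $\ell_{J+1}\le n<\ell_{J+2}$. Then $\ell_J/n\to0$ as $n\to\infty$, and $n\le C\ell_J^{1+3\gamma}$.

Apply (3.3) on the scales $j<J$. By Cauchy's estimate, the mixed derivative at step $j$ has norm $O(\ell_j^{-1/4})$. By Lemma 3.3(b), each of its terms contains the blocks of both $x$ and $y$, and so has weight at least $c(n/\ell_{j+1})^s$. The total contribution of the mixed derivatives is therefore at most
$$C\sum_{j<J}\ell_j^{-1/4}(\ell_{j+1}/n)^s\le Cn^{-1/4}L_J^{1/2-s}=o(n^{-1/4}).$$
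Hence, for some Gibbs state $\mu_J$ of $V_J$,
$$\mu(\sigma_x\sigma_y)=\mu_J(F_J^xF_J^y)+o(n^{-1/4}).$$

Discard the terms of $F_J^x$ that are not contained in $\Lambda_{n/4}(x)$, and do the same at $y$. This costs $O(\ell_J^{-1/4}(\ell_J/n)^s)=o(n^{-1/4})$. Call the remaining functions $f^x$ and $f^y$. Their product is even and is supported in $\Lambda_{2n}(x)$. Its sup norm is at most $C\ell_J^{-1/4}\le Cn^{-1/4}\ell_J^\gamma$.

Let $R=\ell_J^{1+5\gamma}$. The terms of $V_J$ that meet $\Lambda_R(x)$ have total sup norm at most
$$C(R/\ell_J)^2\delta_J\le C\ell_J^{-2\gamma}.$$
By the DLR equation in that box, followed by (2.1),
$$|\mu_J(f^xf^y)-\mathbb E(f^xf^y)|\le Cn^{-1/4}\ell_J^\gamma\big(\ell_J^{-2\gamma}+R^{\kappa'}n/R\big).$$
Here $\kappa'>0$ is arbitrary and $n/R\le C\ell_J^{-2\gamma}$. For small $\kappa'$, the right side is $o(n^{-1/4})$.

Finally, average over the disjoint boxes $Y=\Lambda_{n/3}(x)$ and $Y'=\Lambda_{n/3}(y)$. Apply Lemma 2.2(b) term by term, using (3.12) and $D^{1/8}\le Cw$. This gives
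$$\|\mathbb E_Yf^x-\mathbb E_Y\sigma_x\|\le C|\lambda|n^{-1/8},\qquad\|\mathbb E_Y\sigma_x\|\le Cn^{-1/8},$$
and the same bounds at $y$. Therefore
$$\mathbb E(f^xf^y)=\mathbb E(\sigma_x\sigma_y)+O(|\lambda|n^{-1/4}),$$
which proves (1.2).

Suppose now that $\lambda v\ge0$. Applied to the plus state, (1.2) shows that the spontaneous magnetization vanishes at $\beta_c(\lambda)$. It also shows that the susceptibility is infinite there. For summable translation-invariant ferromagnets, the susceptibility is finite at every temperature above the Curie point [ABF]. Hence $\beta_c(\lambda)$ is the inverse Curie temperature. This proves Theorem 1.1, given Lemmas 2.2 and 3.1. ∎

## 4 Proof of the partition function inequalities

We use the critical random-cluster measure $\varphi$ with cluster weight $2$ and $p=1-e^{-2\beta_0}$, together with the FKG inequality and the Edwards–Sokal coupling [G]. We also need three known estimates.

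- **(F1)** Under any boundary condition on the annulus, the decreasing event $\mathcal O_n$ that no open path joins $\Lambda_n$ to $\partial\Lambda_{2n}$ has probability at least $c>0$ [DHN].
- **(F2)** There is $M_0$ such that the probability of any event determined by the edges of $\Lambda_n$ changes by at most a factor $2$ when the boundary condition on $\Lambda_{M_0n}$ is changed [DHN, DST].
- **(F3)** For the wired measure on $\Lambda_R$, we have $\varphi(\Lambda_r\leftrightarrow\partial\Lambda_R)\le C(r/R)^{1/8}$. This is the one-arm estimate of [DHN] combined with quasi-multiplicativity.

Fix spins $\xi$ on a set $W$, and let $\varphi$ be the measure with $W$ wired. Let $\mathcal C_\xi$ be the decreasing event that no open path joins two opposite spins of $W$. The Ising partition function is $\varphi(\mathcal C_\xi)$ times a factor independent of $\xi$. The edge marginal of the coupling is $\varphi(\cdot\,|\,\mathcal C_\xi)$.

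*Proof of Lemma 2.2(a).* Work in a large finite box, and let $\xi$ be a spin configuration realizing $\omega$. After reversing the couplings along $\Gamma$, the partition function has the same expansion, with $\mathcal C_\xi$ replaced by another event $\mathcal C'$. This is the event that some extension of $\xi$ satisfies every open edge, where an edge crossed by $\Gamma$ is satisfied when its spins disagree. It is again decreasing, and
$$\mathbb E(\mathcal D_\Gamma|\omega)=\varphi(\mathcal C')/\varphi(\mathcal C_\xi).$$

Let $\mathcal O=\mathcal O_r$ in the inner case and $\mathcal O=\mathcal O_{R/2}$ in the outer case. On $\mathcal O$, the clusters of $W$ contain no edge crossed by $\Gamma$. Hence $\mathcal C'\cap\mathcal O\subset\mathcal C_\xi$. By FKG and (F1), $\varphi(\mathcal C_\xi)\ge c\,\varphi(\mathcal C')$.

*Proof of Lemma 2.2(b).* If no cluster joins $\Lambda_r$ to $\partial\Lambda_R$, flipping all clusters that meet $\Lambda_r$ preserves the conditional law of the spins and reverses the sign of $f$. So
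$$|\mathbb E_{\Lambda_R}f|\le\|f\|\,\varphi(\Lambda_r\leftrightarrow\partial\Lambda_R\,|\,\mathcal C_\xi).$$
By FKG the conditioning lowers this probability, and (F3) applies.

*Proof of Lemma 2.2(c).* We first compare boundary conditions. Let $R\ge4M_0n$, and let $\eta$ and $\xi$ be spin configurations on $\Lambda_n$ and $\partial\Lambda_R$. Up to a factor depending only on $\eta$, their joint weight is $\varphi(\mathcal C_{\eta,\xi})$, where $\varphi$ is the measure on the annulus with both boundaries wired together. By FKG and (F1),
$$\varphi(\mathcal C_{\eta,\xi})\asymp\varphi(\mathcal C_{\eta,\xi}\cap\mathcal O_n\cap\mathcal O_{R/2}).$$

The last event is the intersection of two events. One depends on $\eta$ and on the edges of $\Lambda_{2n}$. The other depends on $\xi$ and on the edges outside $\Lambda_{R/2}$. Up to a factor $2$ in the density, $\varphi$ is the wired measure on $\Lambda_R$ conditioned on all edges of $\Lambda_n$ being open. By (F2), the joint weight therefore factorizes, within uniform constants, into a function of $\eta$ times a function of $\xi$. Consequently
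$$\mathbb P(\eta\,|\,\xi)\le C\,\mathbb P(\eta).\tag{4.1}$$

Now put $h=\mathbb E_{\Lambda_n}\sigma_e-\mathbb E\sigma_e$. In the coupling, $e$ is open with probability $p(1+\mathbb E_{\Lambda_n}\sigma_e)/2$. By FKG this is largest for the plus boundary condition, so (2.3) gives $h\le C/n$. Since $\mathbb Eh=0$, it follows that $\mathbb E|h|\le2C/n$.

Choose $n=\lfloor R/4M_0\rfloor$; bounded values of $R$ are trivial. By (4.1),
$$|\mathbb E_{\Lambda_R}\sigma_e-\mathbb E\sigma_e|\le\mathbb E_{\Lambda_R}|h|\le C\,\mathbb E|h|\le C'/R .\qquad∎$$

## Appendix: coarse graining of the weights

We prove Lemma 3.1. The case $|X|=1$ is trivial, so let $N=|X|\ge2$. Take a minimizing tree $T$. Let $d$ be the length of a longest edge, and let $q$ be one plus the sum of the other lengths. Deleting that edge splits $X$ into two sets of diameter less than $q$.

An edge of length $n$ is mapped to an edge of length at most $\lceil n/L\rceil$. The image of $T$ contains a spanning tree of $\bar X$, which has $|\bar X|-1$ edges. Therefore
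$$\frac{w(X)}{w(\bar X)}\ge2^{(N-|\bar X|)/8}\prod_{e\in T}g(|e|)^s,\qquad g(n)=\frac n{\lceil n/L\rceil}.$$
We have $g(1)=1$, and $g(n)\ge\max(2,\frac12\min(n,L))$ for $n\ge2$.

Suppose that $k$ edges have length at least $2$. Deleting them leaves $k+1$ subtrees with unit edges. A subtree with $n$ vertices is traced by a walk of fewer than $2n$ points, and any $L$ consecutive points meet at most four large blocks. The subtree thus meets at most $4+8n/L\le4+n/2$ large blocks. Hence
$$N-|\bar X|\ge N/2-4(k+1).$$

Since $s>3/2$, each edge of length at least $2$ satisfies $g^s\ge2^{1/2}g$. Using this for all such edges except the longest, we get
$$\frac{w(X)}{w(\bar X)}\ge c\,2^{N/16}\min(d,L)^s\prod\nolimits'g(|e|),$$
where the product omits the longest edge.

This product is at least $c\min(q,L)/N$. Also $m\le2N\min(d,L)$. Since $(\log2)/16>1/40$, the factor $2^{N/16}$ dominates $e^{aN}N^{1+s}$ up to a constant. This gives (3.1). ∎

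## References

[ABF] M. Aizenman, D. Barsky, R. Fernández, The phase transition in a general class of Ising-type models is sharp, J. Stat. Phys. 47 (1987).

[B] D. Brydges, Lectures on the renormalisation group, in *Statistical Mechanics*, IAS/Park City Math. Ser. 16 (2009).

[BRRZ] C. Behan, L. Rastelli, S. Rychkov, B. Zan, A scaling theory for the long-range to short-range crossover and an infrared duality, J. Phys. A 50 (2017).

[BS] P. Bleher, Ya. Sinai, Investigation of the critical point in models of the type of Dyson's hierarchical models, Commun. Math. Phys. 33 (1973).

[CCK] D. Chelkak, D. Cimasoni, A. Kassel, Revisiting the combinatorics of the 2D Ising model, Ann. Inst. H. Poincaré D 4 (2017).

[DHN] H. Duminil-Copin, C. Hongler, P. Nolin, Connection probabilities and RSW-type bounds for the two-dimensional FK Ising model, Comm. Pure Appl. Math. 64 (2011).

[DST] H. Duminil-Copin, V. Sidoravicius, V. Tassion, Continuity of the phase transition for planar random-cluster and Potts models with $1\le q\le4$, Commun. Math. Phys. 349 (2017).

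[FILS] J. Fröhlich, R. Israel, E. Lieb, B. Simon, Phase transitions and reflection positivity I, Commun. Math. Phys. 62 (1978).

[FMN] M. Fisher, S. Ma, B. Nickel, Critical exponents for long-range interactions, Phys. Rev. Lett. 29 (1972).

[G] G. Grimmett, *The Random-Cluster Model*, Springer (2006).

[GGM] A. Giuliani, R. Greenblatt, V. Mastropietro, The scaling limit of the energy correlations in non integrable Ising models, J. Math. Phys. 53 (2012).

[GM] A. Giuliani, V. Mastropietro, Universal finite size corrections and the central charge in non solvable Ising models, arXiv:1211.3030.

[H] T. Hutchcroft, Critical long-range percolation I–III, preprints (2025).

[HS] C. Hongler, S. Smirnov, The energy density in the planar Ising model, Acta Math. 211 (2013).

[KC] L. Kadanoff, H. Ceva, Determination of an operator algebra for the two-dimensional Ising model, Phys. Rev. B 3 (1971).

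[LB] E. Luijten, H. Blöte, Boundary between long-range and short-range critical behavior in systems with algebraic interactions, Phys. Rev. Lett. 89 (2002).

[LSW] M. Lohmann, G. Slade, B. Wallace, Critical two-point function for long-range $O(n)$ models below the upper critical dimension, J. Stat. Phys. 169 (2017).

[O] OpenAI, Conformal universality of bulk Ising correlations under weak interactions, preprint (September 2026), github.com/openai/math.

[P] M. Picco, Critical behavior of the Ising model with long range interactions, arXiv:1207.1018.

[PS] H. Pinson, T. Spencer, Universality and the two dimensional Ising model, unpublished preprint.

[S] J. Sak, Recursion relations and fixed points for ferromagnets with long-range interactions, Phys. Rev. B 8 (1973).

[W] F. Wegner, Some invariance properties of the renormalization group, J. Phys. C 7 (1974).

[XLFD] T. Xiao, Z. Liu, Z. Fan, Y. Deng, On Sak's criterion for statistical models with long-range interaction, preprint (2025).
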